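# Permanent Selftrapping without Norm Conservation in a Disordered Nonlinear Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large-amplitude wavepackets in the quartic Klein-Gordon chain with disorder. The known selftrapping theorem needs a conserved norm, which this chain lacks, and it does not control the tails of the packet. We prove that, at any coupling and disorder strength, a single site displaced by $A$ launches a solution which is almost periodic and exponentially localized for all times, with probability at least $1-CA^{-c}$. The participation number and all moments of the energy distribution then stay bounded. In almost every realization the same holds for most large displacements of any fixed block of sites. At weak coupling it holds with high probability for each single-site excitation, uniformly in its energy above any fixed positive value.

---

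The normal modes of a disordered harmonic chain, the Anderson modes (AMs), are exponentially localized [1]. Anharmonicity couples them, and simulations then show a subdiffusive growth of the second moment of a wavepacket [2,3]. Kopidakis, Komineas, Flach and Aubry [4] proved that a large enough packet of the discrete nonlinear Schrödinger equation (DNLS) cannot spread to zero amplitude. Their argument rests on norm conservation. It bounds the participation number, but neither the position of the peak nor the second moment. For the Klein-Gordon (KG) chain their evidence was numerical. They proposed that the packet approaches a KAM torus, and asked whether its second moment is finite. Later KG simulations found a selftrapped core with a spreading remainder, whose growth became invisible at the highest energies [3]. Heuristic and numerical arguments suggest that a packet lies on a KAM torus with finite probability [5,6]. Ref. [5] predicts this also for DNLS packets of large norm.

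The closest rigorous work is of two kinds. One constructs special localized solutions: discrete breathers [7], tori of models without harmonic coupling [8,9], and quasiperiodic states of the weakly nonlinear random DNLS [10]. These constructions do not decide the fate of a prescribed initial packet. The other bounds the speed of spreading. Breathers are stable for exponentially long times [11], and localization survives a weak nonlinearity for superpolynomial times [12,13]. Without harmonic coupling, the peak of a packet decays more slowly than any power of time [14]. All these bounds allow complete spreading in the end.

Here we prove selftrapping for infinite times in the KG chain, for the whole packet including its tails. The Hamiltonian is

$$H=\sum_n \frac{p_n^2}{2}+\frac{\tilde\epsilon_n}{2}u_n^2+\frac{u_n^4}{4}+\frac V2(u_{n+1}-u_n)^2 .\tag{1}$$

Here $V>0$, and the $\tilde\epsilon_n$ are independent and uniform in $[1-\frac W2,1+\frac W2]$ with $0<W<2$. Ref. [4] has $W=1$. Data of finite energy have unique global solutions. With $b_n=\tilde\epsilon_n+2V$, the AMs are the eigenvectors of $(L\phi)(n)=b_n\phi(n)-V[\phi(n+1)+\phi(n-1)]$.

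We call a packet *trapped* if, for some $\mu>0$, the solution is Bohr almost periodic in the norm $\sup_n e^{\mu|n|}(|u_n|+|p_n|)$. This is a Borel condition on the data and the disorder. The energy density of a trapped packet obeys $E_n(t)\le Ce^{-2\mu|n|}$ for all $t$. Hence its participation number $(\sum E_n)^2/\sum E_n^2$ and all its moments are bounded. For an excitation $(u_0,p_0)$ of the single site $0$, put $A=(u_0^4+2p_0^2)^{1/4}$. Our result has three parts.

**(I)** *For all $V,W$ there are $C,c>0$ such that a single-site displacement ($p_0=0$) is trapped with probability at least $1-CA^{-c}$.*

**(II)** *For all $V,W$ and every finite interval $B$, the following holds almost surely. Among the packets with $p=0$, with $u=0$ outside $B$, and with $u|_B\in[-A,A]^B$, the Lebesgue fraction of trapped ones tends to $1$ as $A\to\infty$.*

**(III)** *For all $W$ and $A_0>0$ there are $C,c>0$ such that each single-site excitation with $A\ge A_0$ is trapped with probability at least $1-CV^c$.*

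The proof first decouples the excited core from the rest of the chain by averaging, with a shift of the neighboring momenta like that of Ref. [15]. It then runs Arnold's iteration [16] with spatial weights [8,9], in Cartesian mode variables as in Ref. [17]. The main obstacle is that the AM frequencies are not independent. We control them through their gradients in the disorder, as in Ref. [18], and through a uniform shift of the potential, an idea from Ref. [13].

We use two known facts about the linear problem. First, the normalized eigenvectors of $L$ restricted to a finite interval satisfy

$$\mathbb E\sum_\phi|\phi(n)\phi(n')|\le C_0e^{-2\gamma|n-n'|},\tag{2}$$

with $C_0,\gamma>0$ independent of the interval [19]. For small $V$ one may take $C_0$ independent of $V$ and $\gamma\ge c\ln(1/V)$ [20]. Second, the restriction of $L$ to a finite set $\Lambda$ has two eigenvalues within distance $\delta$ with probability at most $C|\Lambda|^2\delta$, uniformly for bounded $V$. This follows from Minami's estimate [21].

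All three parts will follow from one statement, (K) below. Unmarked vector norms are maximum norms. Let $B$ be a finite interval and $\langle n\rangle=\operatorname{dist}(n,B)$. Let $H_{\rm out}$ be (1) with $u=p=0$ on $B$. Consider

$$\mathcal H=h(y)+H_{\rm out}(u,p)+F(y,\theta,u,p),\tag{3}$$

with actions and angles $(y,\theta)\in\mathbb R^B\times\mathbb T^B$, and an initial point $(y^0,\theta^0,u^0,p^0)$. The random parameter is $w=(a,(b_n)_{n\notin B})$, where $a$ is independent of these $b_n$ and uniform in a cube of side $\alpha$ in $\mathbb R^B$. Assume the following for some $\sigma\in(0,1)$.

(a) $V,C_0,\alpha\le1/\sigma$ and $\gamma\ge\sigma\ln(2+1/V)$.

(b) The function $h$ depends on $w$ only through $a$. The function $F$ and the initial point involve only $a$, the core variables and the sites $\langle n\rangle\le2$. All are real analytic, and holomorphic for $|y|,|\mathrm{Im}\,\theta|,|u|,|p|<\sigma$ and $w$ within $\sigma$ of its real range. There $|F|,|y^0|,|u^0|,|p^0|\le\varepsilon$, and the first derivatives of $\theta^0$ and $\nabla_yh$ are at most $1/\sigma$.

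(c) The frequency $\Omega(a)=\nabla_y h(0)$ satisfies $|\nabla_a(k\cdot\Omega)|_1\ge\sigma|k|_1$ on the cube, for all $k$. Either $\alpha=1$, or $|B|=1$ and $\Omega\ge\sigma/\alpha$.

**(K)** *There are $c,\varepsilon_0>0$, depending only on $\sigma,W,|B|$, such that for $\varepsilon<\varepsilon_0$ the solution is trapped, with $|y|,|u|,|p|\le\varepsilon^c$ for all times, with probability at least $1-\varepsilon^c$.*

Let us first deduce (I)–(III). For $B=\{0\}$ take $a=b_0/A$, so that $\alpha=W/A$. Let $(J,\theta)$ be the action-angle variables of $h_B=p_0^2/2+b_0u_0^2/2+u_0^4/4$, with $\theta=0$ at the right turning point. Write $u_0=U(J,\theta)$, let $\varpi(J)$ be the frequency, and let $(J^*,\theta^*)$ be the initial point.

Rescaling $u_0$ by $A$ and $p_0$ by $A^2$ gives a compact family of orbits, with parameter $b_0/A^2$. So these functions are holomorphic for $|J-J^*|<cA^3$, $|\mathrm{Im}\,\theta|<c$ and complex changes of $a$ smaller than $c$. There $U=O(A)$ and $|\varpi|\asymp A$, and each $J$ derivative gains a factor $A^{-3}$.

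If $\bar A$ is the turning amplitude, the period is

$$T=4\int_0^{\pi/2}\left[b_0+\tfrac12\bar A^2(1+\sin^2\varphi)\right]^{-1/2}d\varphi .$$

At fixed initial data, $\partial\bar A^2/\partial b_0=-(\bar A^2-u_0^2)/(b_0+\bar A^2)\ge-1$. The bracket is of order $A^2$, and its $b_0$ derivative is at least $\frac12\cos^2\varphi$. Hence $\Omega=2\pi/T$ obeys $\partial_a\Omega\ge c$ and $\Omega\ge cA$, which is (c).

For a block $B$ we condition on the disorder in $B$. We take for $a$ the initial displacement, ranging over a unit cube which contains a point $A\bar a$ with $|\bar a|\le1$ and

$$\Big|\sum_{n\in B} k_n|\bar a_n|\Big|\ge\delta_0|k|_1^{-|B|}\quad\text{for all integer }k\ne0.\tag{4}$$

Constants may now depend on $\delta_0$, and $U,\varpi$ refer to the purely quartic oscillator, whose frequency is $c_1$ times its amplitude. In the scaled actions $J/A^3$, the Hamiltonian of the isolated block divided by $A^4$ is an $O(A^{-2})$ analytic perturbation of uncoupled quartic oscillators. Within $O(A^{-0.1})$ of the scaled actions of $\bar a$, (4) bounds all divisors with $|k|_1\le\ln^2A$ below by $(\ln A)^{-C}$.

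Two ordinary averaging steps with this cutoff (Eq. (14) below) reduce the perturbation first to $O(A^{-3.8})$ and then to $O(A^{-7})$. They move the scaled variables by $O(A^{-1.8})$ and change the integrable part by $O(A^{-2})$. In the new unscaled variables, the block Hamiltonian is therefore $h_B(J)+O(\delta)$ with $\delta=A^{-0.8}$, and

$$u_n=U(J_n,\theta_n)+O(\delta),\qquad \partial h_B/\partial J_n=\varpi(J_n)+O(\delta).\tag{5}$$

The initial angles $\theta_n^*$ lie within $O(\delta)$ of $0$ or $\pi$. Also $\Omega_n=\pm c_1a_n+O(\delta)$ on a complex neighborhood of the cube, so Cauchy's estimate gives (c). For a single site, (5) holds with $\delta=0$.

In both cases the core is coupled to the outside by $-V\sum u_nu_{n'}$, summed over the two boundary bonds with $n\in B$. Put

$$G_n=-\frac1{\varpi(J_n)}\int_0^{\theta_n}U(J_n,\theta)\,d\theta .$$

By the symmetries of the oscillator, $G_n$ is periodic and vanishes at $\theta_n=0,\pi$. It is $O(1)$.

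The time-one flow of $V\sum G_nu_{n'}$ conserves $G_n$ and $u_{n'}$, and shifts $p_{n'}$ by $-VG_n$. It moves $J$ by $O(V)$ and $\theta$ by $O(VA^{-3})$, so it changes $U$ by $O(VA^{-2})$. By (5), the change of $h_B$ cancels the coupling. The Hamiltonian becomes

$$h_B+H_{\rm out}+\sum\left(\tfrac12V^2G_n^2-VG_np_{n'}\right)+O(V^2A^{-2}+\delta).$$

For each term of this sum, take the $\theta_n$ primitive of its oscillating part and divide by $\varpi(J_n)$. The flow generated by the sum of these functions moves $J,\theta,u_{n'}$ by $O(V/A)$. It removes the oscillating parts with an error $O(V/A+\delta)$, which involves only the sites $\langle n\rangle\le2$. For bounded $y=J-J^*$ the remaining mean is constant up to $O(V^2A^{-3})$, and we drop the constant.

This gives (3) and (b), with $\varepsilon$ of order $V/A+\delta+V\max|G_n(J^*,\theta^*)|$. For a single site, $|p_0|\ge cA^2\operatorname{dist}(\theta^*,\pi\mathbb Z)$ at real $a$, and complex $a$ moves $\theta^*$ by $O(1/A)$. Thus we may take

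$$\varepsilon=CV\left(\frac1A+\frac{|p_0|}{A^2}\right).\tag{6}$$

The transformations are analytic and affect finitely many sites, so they preserve trapping. Hence (K) yields (I) and (III).

For a block, $\varepsilon=CA^{-0.8}$. The expected untrapped fraction in the cubes satisfying (4) is thus $O(A^{-c})$. By Markov's inequality and the Borel-Cantelli lemma, this fraction tends to zero almost surely along $A=2^i$. The other cubes fill a fraction $O(\delta_0)$. Letting $\delta_0\to0$ and comparing $A$ with the next power of $2$ gives (II).

We now prove (K), in five steps. Put $\mu=\sigma/8$, so that $\gamma\ge4\mu$, and $\vartheta=\mu/1000$. A constant $\eta\le\vartheta$ is fixed in the second step, and $\varepsilon$ is then taken small. Let $m$ be the least integer with $1.01^m\ge20$. For $s\ge0$ define

$$R_s=1.01^sR_0,\quad\lambda_s=e^{-\mu R_s},\quad\rho_s=\lambda_s^{1/5},\quad N_s=\lceil R_s^2\rceil,$$

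where $R_0$ is fixed by $\lambda_m^3=\varepsilon$. Constants and powers of $R_s$ will be absorbed into small powers of $\lambda_s$.

Let $L_s$ be the restriction of $L$ to $\Lambda_s=\{1\le\langle n\rangle\le N_s\}$. Let $\mathcal G_0$ be the set of $w$ with three properties:

- For every $s$, the eigenvalues of $L_s$ are at least $e^{-\eta R_s}$ apart.
- For every $s$, the eigenvectors of $L_s$ obey $\sum_\phi|\phi(n)\phi(n')|\le e^{\eta R_s-2\gamma|n-n'|}$.
- For integer $k$ with $0<|k|_1\le R_m^{3/2}$, we have $|k\cdot\Omega|\ge\lambda_0^{1/20}$.

The first two fail with probability at most $C\sum_sN_s^2e^{-\eta R_s}$. The third is automatic if $\alpha\ne1$. If $\alpha=1$, (b) and (c) divide the cube into boundedly many subcubes, on each of which one partial derivative of $k\cdot\Omega$ is bounded away from zero. Each $k$ then costs probability $C\lambda_0^{1/20}$. So $\mathbb P(\mathcal G_0)\ge1-\varepsilon^c$.

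We shall construct decreasing sets $\mathcal G_s$. The *cells* of level $s$ are obtained by bisecting the ranges of $a$ and of $b_n$, $n\in\Lambda_s$, until each side is at most $\rho_s$. We keep only the cells $Q$ which meet $\mathcal G_s$, and mark a point $w_Q\in Q\cap\mathcal G_s$ in each. All objects of level $s$ will be holomorphic on the complex $\rho_s$-neighborhood $\hat Q$, and real for real $w$.

*The first step is to follow the AMs from level to level.* Draw a circle of radius $\frac12e^{-\eta R_s}$ around an eigenvalue of $L_s(w_Q)$. On it the resolvent kernel is at most $2e^{2\eta R_s-2\gamma|n-n'|}$. Since $\rho_s|\Lambda_s|e^{2\eta R_s}\ll1$, the Neumann series at most doubles this bound on $\hat Q$. The contour integral therefore continues each eigenpair $(\omega^2,\phi)$ to $\hat Q$, with $\phi^T\phi=1$. The vector $\phi$ moves by at most $\lambda_s^{1/6}$, and $|\phi(n)\phi(n')|\le2e^{\eta R_s-2\gamma|n-n'|}$.

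Call $x$ a center of $\phi$ if $|\phi(x)|\ge|\Lambda_s|^{-1}$ on $\hat Q$. Then

$$|\phi(n)|\le e^{2\eta R_s-2\gamma|n-x|}.\tag{7}$$

When a mode $j$ first appears, we choose for $x_j$ a maximum of $|\phi_j|$ at the marked point. Then $|\phi_j(x_j)|\ge\frac12|\Lambda_s|^{-1/2}$ on $\hat Q$.

A mode with $\langle x_j\rangle\le N_s/2$ solves the eigenvalue equation of $L_{s+1}$ up to $Ce^{2\eta R_s-\gamma N_s}$. At the marked point of a subcell, its eigenvalue is thus that close to a unique eigenvalue of $L_{s+1}$. It moves by at most $2\rho_{s+1}$ on the neighborhood of the subcell. Applying the new contour integral to $\phi_j^s$ gives, for a suitable sign,

$$\|\phi_j^{s+1}-\phi_j^s\|_2+|\omega_j^{s+1}-\omega_j^s|\le e^{-\gamma N_s/2}.\tag{8}$$

These inherited modes are distinct by orthogonality. They keep their labels, and by (8) $x_j$ remains a center at all later levels.

Every other mode of $L_{s+1}$ has $\langle x_j\rangle>N_s/4$. Indeed, by (7) and (8), the unit vector at a site $\langle x\rangle\le N_s/4$ is within $e^{-\gamma N_s/3}$ of the span of the inherited modes. A mode orthogonal to them cannot peak there.

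Put $\ell(n)=R_m+\langle n\rangle$ and $\ell_j=\ell(x_j)$. A mode which appears at level $s$ has $\ell_j\ge R_s$. Bound it there by (7), and bound each later increment by the geometric mean of the bounds from (7) and (8). This gives, at all levels,

$$|\phi_j^s(n)|\le e^{3\eta\ell_j-\gamma|n-x_j|}.\tag{9}$$

A mode with $\ell_j\le X$ therefore has at least half its weight in $\langle n\rangle\le2X$, so there are at most $8X$ such modes. In particular $\sum_je^{-c\ell_j}\to0$ as $\varepsilon\to0$, uniformly in $s$, for each $c>0$.

For an integer vector $k$ indexed by $B$ and the modes, put $\|k\|=|k_B|_1+\sum_j|k_j|\ell_j$. For $0<\tau\le1$,

$$\sum_ke^{-\tau\|k\|}\le\coth^{|B|}\!\frac\tau2\;\prod_{i\ge1}\coth\frac{\tau i}{16}\le e^{C/\tau}.\tag{10}$$

Call a mode *active* at level $s$ if $\ell_j\le R_s$. None is active for $s\le m$. Since $R_{s+m}<N_s/4$, the modes active at level $s+m$ are already labeled at level $s$. Let $\mathcal K_s$ consist of the $k\ne0$ supported on $B$ and the active modes, with $\|k\|\le R_s^{3/2}$. Taking $\tau=R_s^{-3/4}$ in (10) gives $|\mathcal K_s|\le\exp(CR_s^{3/4})$.

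*The second step shows that no combination of AM frequencies is flat in the disorder.* Let $g=\sum_jk_j\omega_j^s$. Let $d$ be the maximum of $|\partial_eg|$ and $|\partial_e^2g|$ at $w_Q$, over real directions $|e|\le1$ in the variables $b_n$. We claim that

$$|k_j|\le e^{\vartheta\ell_j}d\qquad\text{for all }j.\tag{11}$$

Put $\kappa_j=k_j\omega_j^{-3}$ and $K=\sum_j\kappa_j\phi_j\phi_j^T$. Since $\partial\omega_j/\partial b_n=\phi_j(n)^2/2\omega_j$, we have $\partial g/\partial b_n=\frac12(L_sK)(n,n)$. A uniform shift of all $b_n$ leaves the eigenvectors fixed. The derivative of $\partial g/\partial b_n$ along that shift is thus $-\frac14K(n,n)$. By polarization,

$$|K(n,n)|\le8d,\qquad|(L_sK)(n,n)|\le2d .$$

Each mode lives on one half of $\Lambda_s$. Number the sites of a half by $n=1,\dots,N_s$, starting next to $B$. Put $K_r(n)=K(n,n+r)$, equal to zero outside this range. Then

$$V[K_1(n)+K_1(n-1)]=b_nK_0(n)-(L_sK)(n,n).$$

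For $r\ge1$ and $n+r\le N_s$, the relation $KL_s=L_sK$ reads

$$K_{r+1}(n)-K_{r+1}(n-1)=\frac{b_{n+r}-b_n}{V}K_r(n)+K_{r-1}(n+1)-K_{r-1}(n).$$

Sum these relations from $K_r(0)=0$, using $\sum_{n'\le n}e^{\eta n'}\le2e^{\eta n}/\eta$. Induction on $r$ gives

$$|K_r(n)|\le8d\,M^re^{\eta n},\qquad M=C(1+1/V)/\eta .$$

Choose $i$ to maximize $|\kappa_i|e^{-\vartheta\ell_i}$. Split $\phi_i=\phi'+\phi''$, where $\phi'$ is the part within distance $r=\lfloor12\eta\ell_i/\gamma\rfloor$ of $x_i$. By (9), $\|\phi''\|_2\le Ce^{-9\eta\ell_i}$. By (9), the choice of $i$, and $|\ell_j-\ell_i|\le|x_j-x_i|$,

$$\|K\phi'\|_2\le C|\kappa_i|\sum_je^{\vartheta(\ell_j-\ell_i)+3\eta(\ell_i+\ell_j)-\gamma|x_i-x_j|/2}\le C|\kappa_i|e^{7\eta\ell_i}\sum_je^{-\eta\ell_j}.$$

In the identity $\kappa_i\|\phi'\|_2^2=\langle\phi',K\phi'\rangle+\langle K\phi',\phi''\rangle$, the last term is therefore at most $|\kappa_i|/4$, while $\|\phi'\|_2^2\ge3/4$. Hence

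$$|\kappa_i|\le16(2r+1)M^{2r}e^{\eta(\ell_i+r)}d .$$

By (a), $\ln M\le C\gamma\ln(1/\eta)$ with $C$ independent of $\eta$. We fix $\eta$ so small that the right side is at most $e^{\vartheta\ell_i/2}d$. Then $|\kappa_j|e^{-\vartheta\ell_j}\le e^{-\vartheta\ell_i/2}d$ for all $j$. The $\omega_j$ are bounded and $\ell_i>R_m$ is large, so (11) follows.

*The third step truncates the Hamiltonian to the active modes.* Write

$$u=\sum_{j\ \rm active}\frac{z_j'+\zeta_j'}{\sqrt{2\omega_j^s}}\,\phi_j^s,\qquad p=i\sum_{j\ \rm active}\sqrt{\frac{\omega_j^s}2}\,(z_j'-\zeta_j')\,\phi_j^s .$$

Real states have $\zeta_j'=\bar z_j'$, and the quadratic part of $H_{\rm out}$ is $\sum\omega_j^sz_j'\zeta_j'$. Let $c_j^s\in\mathbb C^2$ be these coordinates for the component of $(u^0,p^0)$ along $\phi_j^s$. Let $c_j$ be their value when $j$ first becomes active. By (9) and $\varepsilon=e^{-3\mu R_m}$, we have $|c_j|\le e^{-2\mu\ell_j}$.

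Set $(z_j',\zeta_j')=(z_j,\zeta_j)+c_j^s-c_j$. By (8) this shift is smaller than $e^{-\mu\ell_j}$. We obtain a symplectic embedding $T_s$ of the variables $(y,\theta,z,\zeta)$. Consider $H^s=\mathcal H\circ T_s$ on

$$D_s^*:\quad|y|,|\mathrm{Im}\,\theta|<\sigma,\qquad|z_j|,|\zeta_j|<e^{-\mu\ell_j}.$$

There $|u|,|p|\le C\sum_je^{-(\mu-3\eta)\ell_j}<\sigma/2$. We claim that on $D_{s+1}^*$

$$\Big|H^{s+1}-H^s-\sum_{j\ \rm newly\ active}\omega_j^{s+1}z_j\zeta_j\Big|\le\lambda_s^{3.9}.\tag{12}$$

By (8), updating the previously active modes costs less than any power of $\lambda_s$. Let $(\delta u,\delta p)$ be the contribution of the newly active ones, which have $\ell_j>R_s$. From (9) and $\gamma\ge4\mu$,

$$|u_n|,|\delta u_n|\le\lambda_s^{-0.005}e^{-\mu\ell(n)},\qquad\sum_ne^{-3\mu\ell(n)}(|\delta u_n|+|\delta p_n|)\le\lambda_s^{3.995}.$$

So the quartic term changes by at most $C\lambda_s^{3.98}$. So does $F$, whose derivatives in $u_n,p_n$ are at most $C\varepsilon\le Ce^{-3\mu\ell(n)}$ for $\langle n\rangle\le2$. This proves (12).

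*The fourth step is the iteration.* The actions $I=(y,(z_j\zeta_j))$ generate the rotations $\theta\to\theta+\beta_B$, $z_j\to e^{i\beta_j}z_j$, $\zeta_j\to e^{-i\beta_j}\zeta_j$. Put $\tau_s=2\sum_{i<s}R_i^{-1/4}$, which is uniformly small. We construct a point $\xi^s$ and a symplectic map $\Psi_s$ from

$$D_s:\quad|\mathrm{Im}\,\theta|<\frac\sigma2-\tau_s,\quad|z_j|,|\zeta_j|<e^{-(\mu+\tau_s)\ell_j},\quad|I-I(\xi^s)|<\lambda_s$$

into $D_s^*$, such that

$$H^s\circ\Psi_s=h_s(I)+f^s,\quad|f^s|\le\lambda_s^{3.8},\quad\Psi_s(\xi^s)=(y^0,\theta^0,(c_j)).\tag{13}$$

The last condition ties the construction to the prescribed initial data. We also require that $\nabla h_s$ have Lipschitz constant at most $\lambda_s^{-0.4}$ on the convex set $I(D_s)$.

Let $\nu^s=\nabla h_s(I(\xi^s))$, extended by $\nu_j^s=\omega_j^s$ for inactive modes. Our last requirement is $|\nu_j^{s+1}-\nu_j^s|\le\lambda_s^{1.7}$ for core indices and inherited modes. Define

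$$\mathcal G_{s+1}=\{w\in\mathcal G_s:\ |k\cdot\nu^s(w)|\ge\lambda_s\ \text{ for all }k\in\mathcal K_{s+m}\}.$$

Each divisor is thus tested $m$ levels before it is used. At level $0$ we take $\Psi_0=\mathrm{id}$, $h_0=h$ and $\xi^0=(y^0,\theta^0)$.

Suppose level $s\ge m$ is constructed, and let $s'=s-m$. For $w\in\hat Q$, throughout $D_s$,

$$|\nabla h_s(I;w)-\nu^{s'}(w_Q)|\le\lambda_s^{0.6}+2\lambda_{s'}^{1.7}+C\rho_s/\rho_{s'}\le3\lambda_{s'}^{1.7}.$$

The third term is Cauchy's estimate for $\nu^{s'}$, whose oscillation is bounded, and we used $\lambda_s\le\lambda_{s'}^{20}$. The marked point passed the test at level $s'$. Hence $|k\cdot\nabla h_s|\ge\lambda_{s'}/2\ge\lambda_s^{0.1}$ for $k\in\mathcal K_s$. For $s<m$ the bound $\lambda_s^{0.1}$ follows from the definition of $\mathcal G_0$, because $\nabla h_s=\Omega(w_Q)+O(\rho_0)$.

Write $\lambda=\lambda_s$ and $f=f^s$. Let $D'$ be $D_s$ with $\tau_s$ increased by $R_s^{-1/4}$. Let $D''$ be $D_s$ with $\tau_{s+1}$ in place of $\tau_s$ and with action radius $\lambda/2$. The $3\lambda^{1.05}$-neighborhood of $D''$ lies in $D'$.

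Expand $f=\sum_kf_k$ in Fourier components under the rotations. Shifting $\beta$ into the complex domain gives $|f_k|\le\lambda^{3.8}\exp(-R_s^{-1/4}\|k\|)$ on $D'$. The mean $f_0$ is invariant under complex rotations, and even in each $z_j$ on $z_j=\zeta_j$. It is therefore a holomorphic function of $I$. Put

$$f_<=\sum_{k\in\mathcal K_s}f_k,\qquad\chi=\sum_{k\in\mathcal K_s}\frac{f_k}{i\,k\cdot\nabla h_s},\qquad f_>=f-f_0-f_<.$$

Then $\{h_s,\chi\}=-f_<$. By (10), on $D'$ we have $|f_<|\le\lambda^{3.75}$, $|\chi|\le\lambda^{3.65}$ and $|f_>|\le\lambda^6$. By Cauchy's estimate, for $|t|\le1$ the flow $\Phi^t$ of $\chi$ moves points of $D''$ by at most $\lambda^{2.6}$. Its derivative is within $\lambda^{1.5}$ of the identity. Taylor's formula gives

$$(h_s+f)\circ\Phi^1=h_s+f_0+f_>+\int_0^1\{f-(1-t)f_<,\chi\}\circ\Phi^t\,dt.\tag{14}$$

There are $O(R_s)$ variables, so the integral is at most $CR_s\lambda^{3.75+3.65-2.1}\le\lambda^5$.

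In the old variables put $\Psi_{s+1}=\Psi_s\circ\Phi^1$ and $\xi^{s+1}=\Phi^{-1}(\xi^s)$. In the newly active ones let $\Psi_{s+1}$ be the identity and let $\xi^{s+1}$ equal $c_j$. Put

$$h_{s+1}=h_s+f_0+\sum_{j\ \rm newly\ active}\omega_j^{s+1}I_j .$$

Summing the earlier displacements shows that the $j$th coordinates of $\xi^s$ are at most $2e^{-2\mu\ell_j}$ and that its angles are nearly real. So $\xi^s\in D''$, and $D_{s+1}$ projects into $D''$. Equations (12) and (14) give (13) at level $s+1$, since $2\lambda^{3.9}\le\lambda^{3.8\times1.01}$.

The $2\lambda^{2.05}$-neighborhood of $I(D'')$ lies in $I(D_s)$. On $I(D'')$, therefore, $|\nabla f_0|\le\lambda^{1.75}$, and $\nabla f_0$ has Lipschitz constant at most $C\lambda^{-0.3}$. The requirement on $\nabla h_{s+1}$ follows. The frequencies of the core and the previously active modes change by at most $\lambda^{1.75}+C\lambda^{2.6-0.4}\le\lambda^{1.7}$, and (8) covers the others. This closes the induction. The chain rule also gives $\|D\Psi_s\|\le2$.

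*The fifth step bounds the probability of failing a test.* Write $\omega_j^s=\Omega_j$ for $j\in B$. For a mode, $\nu_j^s-\omega_j^s$ is a sum of increments, one for each level $i<s$ at which $j$ is active. Each is at most $2\lambda_i^{1.7}$ and is holomorphic within $\rho_{i+1}$ of $Q$. For a core index there is also an initial term $O(\varepsilon)$. So on $Q$, for $r=1,2$ and $|e|\le1$,

$$|\partial_e^r(\nu_j^s-\omega_j^s)|\le\begin{cases}e^{-\mu\ell_j}&\text{for a mode,}\\ \lambda_0&\text{for }j\in B.\end{cases}\tag{15}$$

Fix $k\in\mathcal K_{s+m}$. If $k_B\ne0$ and $\alpha<\rho_s/2$, then $\Omega\ge\sigma/\rho_s$ by (c), and $k$ passes the test everywhere. Otherwise define $d$ as in the second step for $g=k\cdot\omega^s$, allowing directions in $a$ as well when $k_B\ne0$. All sides of $Q$ in the variables used are then at least $\rho_s/2$. By (c) and (11),

$$|k_B|_1\le d/\sigma,\qquad|k_j|\le e^{\vartheta\ell_j}d,\qquad1\le|k|_1\le\lambda_s^{-0.03}d .$$

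Choose $e$ and $r$ attaining $d$. The level spacing and Cauchy's estimate bound the derivatives of $\omega^s$ up to third order by $Ce^{3\eta R_s}$. So $\partial_e^rg$ varies over $Q$ by at most $C\rho_se^{3\eta R_s}|k|_1\le d/4$. By (15), replacing $\omega^s$ by $\nu^s$ changes it by at most

$$d\Big(\lambda_0/\sigma+\sum_je^{-(\mu-\vartheta)\ell_j}\Big)\le d/4 .$$

Thus $|\partial_e^r(k\cdot\nu^s)|\ge\frac12\lambda_s^{0.03}$ on all of $Q$.

If $|\psi^{(r)}|\ge\Delta$ on an interval, the set $|\psi|<\lambda$ has length at most $C_r(\lambda/\Delta)^{1/r}$ [22]. Apply this along the lines of direction $e$. Their total flux into $Q$ is at most $2(|\Lambda_s|+|B|)|Q|/\rho_s$. So $k$ fails on a fraction at most $\lambda_s^{0.28}$ of $Q$. Summing over $k$ and $Q$ gives $\mathbb P(\mathcal G_s\setminus\mathcal G_{s+1})\le\lambda_s^{1/4}$. Therefore $\mathbb P(\bigcap_s\mathcal G_s)\ge1-\varepsilon^c$.

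It remains to pass to the limit for $w$ in this intersection. Let $X_s(\beta)$ be the image under $T_s\Psi_s$ of $\xi^s$ rotated by real angles $\beta$. From level $s$ to $s+1$, the old coordinates in the image of $\Psi$ change by at most $4\lambda_s^{2.6}$, and the new ones are at most $\lambda_s^2$. In the norm with weight $e^{\mu\langle n\rangle}$, the modes involved have size at most $\lambda_s^{-1.02}$ by (9), and their updates are negligible. Hence $\|X_{s+1}-X_s\|\le\lambda_s^{1/2}$. So $X_s$ converges uniformly to a continuous map $X$ on the infinite torus, with $|y|,|u|,|p|\le\varepsilon^c$. Each frequency $\nu_j^s$ converges to some $\nu_j$.

By (13) and Cauchy's estimate, $X_s(\nu^st)$ solves the equations of motion projected on the active modes, with an error $O(\lambda_s^2)$ in $\ell^2$. It starts from the projected initial point. By (9), these projections converge strongly to the identity. The vector field is continuous on $\ell^2$, so we may pass to the limit in the integrated equations. Thus $X(\nu t)$ is the solution with the prescribed initial data, and it is almost periodic in the weighted norm. This proves (K), and with it (I)–(III).

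The mechanism can be read from Eq. (6). A strongly displaced oscillator is so fast that its neighbors only quiver, and the slow motion it leaves outside has amplitude $O(V/A)$. A larger packet therefore makes the rest of the chain more nearly linear, as anticipated for the DNLS in Ref. [5]. The action of the core takes the place of the norm. Averaging alone would conserve it only for a finite time. The disorder makes its near conservation permanent, by detuning the resonances of all orders.

The exponents $c$ are small and we have not optimized them. A kick at fixed $V$ gives the neighbors a momentum of order $V$ however large $A$ is, which is why kicks appear only in (III). We make no claim about the exceptional realizations, or about moderate parameters such as the values $E=1$, $V=0.25$ simulated in Ref. [4]. In particular, we do not prove the assertion made there that every packet has a bounded participation number.

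To conclude, we have extended the selftrapping theorem to a chain without a conserved norm. With high probability it holds in a much stronger form: the entire packet stays exponentially localized at its initial position for all times. Such a packet lies on an invariant torus from the start, with no chaotic transient. Its time-averaged energy profile exists and has exponential tails, so for these packets the second moment asked about in Ref. [4] is finite.

---

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] A. S. Pikovsky and D. L. Shepelyansky, Phys. Rev. Lett. **100**, 094101 (2008).

[3] Ch. Skokos, D. O. Krimer, S. Komineas and S. Flach, Phys. Rev. E **79**, 056211 (2009).

[4] G. Kopidakis, S. Komineas, S. Flach and S. Aubry, Phys. Rev. Lett. **100**, 084103 (2008).

[5] M. Johansson, G. Kopidakis and S. Aubry, EPL **91**, 50001 (2010).

[6] M. V. Ivanchenko, T. V. Laptyeva and S. Flach, Phys. Rev. Lett. **107**, 240602 (2011).

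[7] C. Albanese and J. Fröhlich, Commun. Math. Phys. **138**, 193 (1991); R. S. MacKay and S. Aubry, Nonlinearity **7**, 1623 (1994).

[8] J. Fröhlich, T. Spencer and C. E. Wayne, J. Stat. Phys. **42**, 247 (1986).

[9] J. Pöschel, Commun. Math. Phys. **127**, 351 (1990).

[10] J. Bourgain and W.-M. Wang, J. Eur. Math. Soc. **10**, 1 (2008); W. Liu and W.-M. Wang, arXiv:2201.00173.

[11] D. Bambusi, Nonlinearity **9**, 433 (1996).

[12] W.-M. Wang and Z. Zhang, J. Stat. Phys. **134**, 953 (2009); L. Mi, Y. Sun, P. Wang and J. Zhao, arXiv:2612.26818.

[13] W. De Roeck, F. Huveneers and O. A. Prośniak, arXiv:2308.11243.

[14] W. De Roeck, L. Giacomin, A. Hannani and F. Huveneers, arXiv:2502.02344.

[15] M. Hairer and J. C. Mattingly, Commun. Pure Appl. Math. **62**, 999 (2009).

[16] V. I. Arnold, Russ. Math. Surv. **18**(5), 9 (1963).

[17] J. Bourgain, J. Funct. Anal. **229**, 62 (2005).

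[18] F. Klopp, Commun. Math. Phys. **303**, 233 (2011).

[19] H. Kunz and B. Souillard, Commun. Math. Phys. **78**, 201 (1980).

[20] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993); M. Aizenman, Rev. Math. Phys. **6**, 1163 (1994); M. Aizenman and S. Warzel, *Random Operators* (AMS, 2015).

[21] N. Minami, Commun. Math. Phys. **177**, 709 (1996); G. M. Graf and A. Vaghi, Lett. Math. Phys. **79**, 17 (2007).

[22] A. S. Pyartli, Funct. Anal. Appl. **3**, 303 (1969).
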